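\documentclass{amsart}

\usepackage[a4paper,hmargin=3cm,vmargin=4cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
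\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The Gauss map of surfaces of minimal type]
{The four-point theorem for the Gauss map of anisotropic minimal surfaces and Weingarten surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Fujimoto, the Gauss map of a complete non-flat minimal surface in $\rr^3$ omits at most four points. We prove the same bound for the solutions of any translation invariant, uniformly elliptic curvature equation which is satisfied by all planes and has Lipschitz dependence on the unit normal. This covers the stationary surfaces of every $C^3$ elliptic parametric integrand and all uniformly elliptic Weingarten surfaces of minimal type. Earlier results for these two classes required the Gauss map to omit an open set and a hemisphere, respectively. The bound is optimal for each equation: any four points are the exact omitted set of some complete solution. We also obtain a curvature estimate for solutions whose Gauss map omits five points.
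\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Sg$ be an oriented surface immersed in $\rr^3$, with Gauss map $N$, shape operator $S$ and mean curvature $H$. Denote by $S^\circ$ the traceless part of $S$. We study the surfaces satisfying an equation
\begin{equation}
\label{eq:main}
H=f(N,S^\circ),
\end{equation}
which is \emph{uniformly elliptic} and \emph{of minimal type}. Roughly, this means that $f$ is a contraction in its second variable and that all planes are solutions (see Section~\ref{subsec:equations} for the exact conditions). The choice $f=0$ gives the minimal surfaces. If $f$ is linear in $S^\circ$ we find, among others, the \emph{anisotropic minimal surfaces}, which are the critical points of an elliptic functional $\int_\Sg\Phi(N)\,da$. If $f$ only depends on $|S^\circ|$ we find the uniformly elliptic \emph{Weingarten surfaces of minimal type}. Our problem is to determine how many directions can be missed by the normals of a complete solution other than a plane.

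For minimal surfaces the answer took three decades. Osserman \cite{osserman} proved Nirenberg's conjecture that $N(\Sg)$ is dense in $\sph$, and then that its complement has zero capacity \cite{osserman2}. Voss \cite{voss} exhibited complete examples omitting any four given points. Xavier \cite{xavier} showed that at most six points can be omitted, and Fujimoto \cite{fujimoto} reached the optimal number four, together with a curvature estimate. All these proofs rest on the Weierstrass representation. So do the extensions to harmonic immersions, for which we refer to \cite{liu-li}.

A general equation \eqref{eq:main} has no such representation, and the Gauss map of a solution is merely quasiregular. Jenkins \cite{jenkins} proved the density of $N(\Sg)$ for complete non-flat anisotropic minimal surfaces. Later work on these functionals has concentrated on graphs, on stable surfaces and on surfaces in a half-space, see for instance \cite{mooney-yang}, \cite{chodosh-li} and \cite{yang}. Simon \cite{simon} showed that entire graphs with quasiconformal Gauss map are planes. The global theory of Weingarten surfaces of minimal type was developed by Sa Earp and Toubiana \cite{saearp-toubiana}. Fern\'andez, G\'alvez and Mira \cite{fgm} proved that a complete uniformly elliptic Weingarten surface whose Gauss map omits an open hemisphere is a plane or a cylinder. As far as we know, in both classes it was open even whether the omitted set has to be finite.

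In Theorem~\ref{th:main} we solve the problem for all the equations above: \emph{the Gauss map of a complete solution which is not a plane omits at most four points, and every set of four points is the omitted set of some complete solution}. We make no assumption on curvature, area growth, stability or embeddedness, and the equation need not be close to the minimal surface equation. In Theorem~\ref{th:estimate} we prove the corresponding curvature estimate, also for equations which are not of minimal type.

Our argument has a point of resemblance with the method of Hurtado and Rosales \cite[Sect.~3.3]{hr} for the stability of surfaces in Sasakian $3$-manifolds, whose Riemannian antecedent is in \cite{fcs}. Given a nowhere vanishing Jacobi function $\psi$, they write any other function as a multiple of $\psi$, and the zero order term of the index form disappears. They take for $\psi$ the normal component of a Killing field, and in \cite[Sect.~5.1]{hr} they carry the argument across an isolated singular point. In $\rr^3$, the normal component of a constant field is nowhere zero only if $N(\Sg)$ lies in a hemisphere. Beyond this case, a similar division can be made with second derivatives.

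Let us explain this for a linear equation. The support function $s=\scal{x,N}$ is a Jacobi function. As a local function on $\sph$ it satisfies $\nabla^2s+sI=S^{-1}$, and this tensor solves a first order elliptic system with zero order terms. Suppose that $B_1$ and $B_2$ are solutions of the system whose non-trivial linear combinations vanish nowhere, and write $S^{-1}=c_1B_1+c_2B_2$. Then $c=c_1+ic_2$ solves a system without zero order terms, so that it is an open map or a constant. In the language of Bers \cite{bers}, $(B_1,B_2)$ is a generating pair. An index count shows that such a pair cannot be regular on the whole sphere, and that four simple poles are exactly what it needs. We place the poles at four omitted points.

In Section~\ref{sec:four} we construct the nonlinear substitute for this pair. It is a family $X_c$, $c\in\cc$, of solutions parameterized by their normal on the sphere minus four points, such that no difference $X_c-X_{c'}$ has branch points. For $f=0$ these are the surfaces of Voss. The quotient above is now replaced by the set of parameters $c$ for which $x-X_c\circ N$ branches. Comparing surfaces at points with the same normal goes back to Alexandrov \cite{alexandrov}, and comparison with a whole family of solutions was used by G\'alvez and Mira \cite{galvez-mira} to classify immersed spheres. The persistence of branch points plays for us the role of the positivity of intersections in \cite{gromov}.

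In Section~\ref{sec:five} we consider a complete solution with bounded curvature which omits a fifth point. We show, by a continuity argument in $c$, that $x-X_c\circ N$ never branches, and this is absurd for topological reasons. The main difficulty is that branch points could enter through the regions where $N$ approaches a pole. We prevent this with barriers defined on the $m$-fold covering of a punctured disc. The symmetry of the covering yields estimates for them which do not depend on $m$ (Lemma~\ref{lem:barriers}). The curvature bound is then removed by rescaling, as Ros \cite{ros} did for minimal surfaces.

The paper has five sections. Section~\ref{sec:prelim} describes the equations and the tools from quasiconformal theory. Section~\ref{sec:four} is devoted to the solutions omitting four directions, and Section~\ref{sec:five} to those with bounded curvature omitting five. Section~\ref{sec:main} contains the main theorems and their applications.

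\section{Preliminaries}
\label{sec:prelim}

Here we specify the class of equations and prepare the analytic tools. By a \emph{surface} we mean a $C^2$ immersion $x:\Sg\to\rr^3$ of a connected $2$-manifold without boundary, together with a unit normal $N$. The shape operator is the symmetric endomorphism $S$ of $N^\perp$ such that $dN=S\,dx$. The open unit disc of $\cc$ is denoted by $\dd$.

\subsection{Uniformly elliptic equations}
\label{subsec:equations}

For a symmetric endomorphism $M$ of a Euclidean plane we write $M=h(M)\,I+M^\circ$, where $h(M):=\frac12\tr M$. With the operator norm,
\[
|M|=|h(M)|+|M^\circ|,\qquad \det M=h(M)^2-|M^\circ|^2.
\]
In particular $H=h(S)$. Let $f(\nu,U)$ be a real function of $\nu\in\sph$ and of a traceless symmetric endomorphism $U$ of $\nu^\perp$. We call equation \eqref{eq:main} \emph{uniformly elliptic with constants} $k\in[0,1)$ and $L,b\geq 0$ if
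\begin{align}
\label{eq:e1}
|f(\nu,U)-f(\nu,U')|&\leq k\,|U-U'|,\qquad |f(\nu,0)|\leq b,
\\
\label{eq:e2}
|f(R\nu,RUR^{-1})-f(\nu,U)|&\leq L\,|R-I|\,(|U|+b),\qquad R\in SO(3).
\end{align}
It is \emph{of minimal type} if these conditions hold with $b=0$. If $x$ is a solution and $\la>0$, then $\la x$ solves the equation given by $\la^{-1}f(\nu,\la U)$, which has constants $k$, $L$ and $b/\la$.

A linear map $M$ between oriented Euclidean planes is a \emph{$K$-saddle} if $|M|^2\leq-K\det M$. A non-zero saddle is invertible, and its inverse is a saddle with the same constant. A symmetric $M$ is a $K$-saddle if and only if $|h(M)|\leq\frac{K-1}{K+1}\,|M^\circ|$. A set $\E$ of symmetric endomorphisms will be called \emph{$K$-elliptic} if differences of its elements are $K$-saddles and every traceless symmetric endomorphism is $M^\circ$ for some $M\in\E$. Equivalently, $\E$ is the entire graph $h(M)=\gamma(M^\circ)$ of a $\frac{K-1}{K+1}$-Lipschitz function. By \eqref{eq:e1}, the sets
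\[
\E_\nu:=\{M\,;\,h(M)=f(\nu,M^\circ)\}
\]
are $K_0$-elliptic, with $K_0:=(1+k)/(1-k)$.

\begin{lemma}
\label{lem:sets}
Let $\E$ be a $K$-elliptic set.
\begin{itemize}
\item[(i)] If $0\in\E$, then $\E^*:=\{M^{-1}\,;\,M\in\E,\ M\neq 0\}\cup\{0\}$ is $K^3$-elliptic.
\item[(ii)] If $Q$ is an isomorphism of Euclidean planes whose singular values have ratio $\kappa\geq 1$, then $Q^t\E Q$ is $\kappa^2K$-elliptic.
\end{itemize}
\end{lemma}

\begin{proof}
The difference $M_1^{-1}-M_2^{-1}=M_1^{-1}(M_2-M_1)M_2^{-1}$ is a product of three $K$-saddles, and so it is a $K^3$-saddle. Moreover $(M^{-1})^\circ=M^\circ/(|M^\circ|^2-h(M)^2)$, which covers a whole ray when $M^\circ$ does. This gives (i). In (ii) the condition on differences is clear. It implies that $M^\circ\mapsto(Q^tMQ)^\circ$, for $M\in\E$, is a bi-Lipschitz map between planes. Such a map is onto.
\end{proof}

\subsection{Quasiregular maps}
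\label{subsec:qr}

A continuous map $g\in W^{1,2}_{loc}$ from a plane domain to $\cc$ is \emph{$K$-quasiregular} if
\begin{equation}
\label{eq:beltrami}
g_{\bar z}=\mu\,g_z\ \text{ a.e.,\quad with }\ |\mu|\leq\tfrac{K-1}{K+1}.
\end{equation}
It is \emph{$K$-quasiconformal} if it is also injective. We say that $g$ is \emph{unbranched} at a point if it is injective near that point. We will use the following standard facts, see \cite[Chs.~3 and 5]{aim}. Convergence of maps is always locally uniform.

\begin{itemize}
\item[(Q1)] For any $\mu$ as in \eqref{eq:beltrami} on $\dd$, there is a quasiconformal solution $\chi$ from $\dd$ onto $\dd$ with $\chi(0)=0$. It extends to a $K$-quasiconformal map of $\cc$, and $|\chi(z)|\leq 16\,|z|^{1/K}$ on $\dd$. The quasiregular solutions on open subsets of $\dd$ are the maps $F\circ\chi$ with $F$ holomorphic. A non-constant quasiregular map is open, it has isolated branch points, positive local degree and non-zero Jacobian a.e., and preimages of null sets are null. Compositions of quasiregular maps are quasiregular and obey the chain rule.

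\item[(Q2)] A locally bounded family of $K$-quasiregular maps is equicontinuous and bounded in $W^{1,2}_{loc}$, and its limits are $K$-quasiregular.

\item[(Q3)] (Hurwitz) Let $g_n$ be $K$-quasiregular maps converging to a non-constant $g$. Each value of $g$ is taken by $g_n$ for large $n$, and each branch point of $g$ is a limit of branch points of $g_n$. If the $g_n$ are injective, so is $g$. If $g$ is injective on an open set, then $g_n$ is injective on any given compact subset of it for large $n$.

\item[(Q4)] Let $\mathcal{C}$ and $\mathcal{B}$ be the Cauchy and Beurling transforms. The latter is an isometry of $L^2(\cc)$. There is an open interval $I_K\ni 2$ such that, for $q\in I_K$, the operators $I-\mu\mathcal{B}$ have uniformly bounded inverses on $L^q(\cc)$. Hence $\|Dg\|_q\leq C\,\|g_{\bar z}-\mu g_z\|_q$ for $g\in W^{1,q}$ with compact support. Every $W^{1,q}_{loc}$ solution of \eqref{eq:beltrami} is quasiregular, lies in $W^{1,q'}_{loc}$ for all $q'\in I_K$, and satisfies on concentric discs
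\[
\osc_{D_r}g\leq C\,r^{1-2/q}\,\|Dg\|_{L^q(D_{2r})}.
\]

\item[(Q5)] A $K$-quasiregular map of $\cc$ which is holomorphic outside $\overline{\dd}$ and equals $z+O(1/z)$ at infinity is called \emph{principal}. The principal maps are homeomorphisms and form a compact family. Every $K$-quasiconformal map $g$ of $\cc$ is quasisymmetric:
\[
\frac{|g(z_1)-g(z)|}{|g(z_2)-g(z)|}\leq\eta_K\left(\frac{|z_1-z|}{|z_2-z|}\right),
\]
where $\eta_K$ is a homeomorphism of $[0,\infty)$ depending only on $K$.
\end{itemize}

The next lemma is a version of the classical $C^{2,\alpha}$ estimate for equations in two variables.

\begin{lemma}
\label{lem:regularity}
Let $u\in C^1\cap W^{2,q}$ on a disc, with $q>2$ and $|Du|\leq 1$. Suppose that the graph of $u$ satisfies a.e.\ a uniformly elliptic equation. Then $u$ is locally $C^{2,\alpha}$. The exponent $\alpha>0$ and the interior bounds only depend on $k$, $L$, $q$, the disc, and upper bounds for $b$ and $\|D^2u\|_q$.
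\end{lemma}

\begin{proof}
We have $D^2u=-\sqrt{1+|Du|^2}\,J^tSJ$, where $J$ is the differential of the graph map. By Lemma~\ref{lem:sets} (ii) the equation reads $D^2u\in\mathcal{G}(Du)$, for certain $2K_0$-elliptic sets $\mathcal{G}(\xi)$. By \eqref{eq:e2}, any $M\in\mathcal{G}(\xi)$ lies at distance at most $C\,|\xi-\xi'|\,(|M|+b)$ from $\mathcal{G}(\xi')$. Therefore every difference quotient $\phi$ of $u_z$ satisfies
\[
|\phi_{\bar z}-\mu\,\phi_z|\leq C\,(|D^2u|+b)\,|\phi|,
\]
for some $\mu$ as in \eqref{eq:beltrami} with $K=2K_0$. We may decrease $q$ so that $2<q\in I_K$. For a cut-off function $\eta$ supported in a disc of radius $r$, (Q4) gives
\[
\|D(\eta\phi)\|_q\leq C\,\|\eta\phi\|_\infty+C\,\|\phi\,D\eta\|_q.
\]
As $\|\eta\phi\|_\infty\leq C\,r^{1-2/q}\,\|D(\eta\phi)\|_q$, the first term on the right is absorbed when $r$ is small. The second one is controlled by $\|D^2u\|_q$. This bounds $u$ in $W^{3,q}_{loc}$, and hence in $C^{2,1-2/q}_{loc}$.
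\end{proof}

\subsection{Fronts}
\label{subsec:fronts}

Given $v\in\sph$, take positive orthonormal coordinates in $\rr^3$ with third axis $v$, and set
\[
p_v(\nu):=\frac{\nu_1+i\nu_2}{\nu_3}\quad(\nu\in\sph,\ \nu_3>0),\qquad \pi_v(y):=y_1-iy_2\quad(y\in\rr^3).
\]
Each plane $\nu^\perp=T_\nu\sph$ is oriented by $\nu$.

Let $N$ be a continuous map from a connected oriented Riemannian surface to $\sph$. A \emph{$K$-front with normal $N$} is a continuous $W^{1,2}_{loc}$ map $y$ into $\rr^3$ such that, almost everywhere, $dy$ takes values in $N^\perp$ and is a $K$-saddle. Then
\begin{equation}
\label{eq:front}
\pi_v y\ \text{ is $(K/\tau)$-quasiregular on }\{\scal{N,v}>\tau\},\quad\text{for all } v\in\sph,\ \tau\in(0,1).
\end{equation}
Conversely, if $\scal{dy,N}=0$ and \eqref{eq:front} holds for $\tau$ close to $1$, then $y$ is a $K$-front. To see this, let $v$ range over a countable dense set and let $\tau\to 1$. It follows from (Q2) that a limit of $K$-fronts with convergent normals is a $K$-front. Also, if one of the maps in \eqref{eq:front} is constant near a point, then $y$ is constant near that point, and hence everywhere by (Q1).

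\begin{lemma}
\label{lem:front}
Let $y$ be a front, and suppose that $\pi_vy$ is unbranched at a point $P$ with $\scal{N(P),v}>0$. Then $y$ maps a neighbourhood of $P$ homeomorphically onto a $C^1$ graph over $v^\perp$ with unit normal $N$. In particular, $\pi_{v'}y$ is unbranched at $P$ whenever $\scal{N(P),v'}>0$.
\end{lemma}

\begin{proof}
Near $P$ the map $\pi_vy$ is quasiconformal, and quasiconformal changes of variable preserve $W^{1,2}_{loc}$. Thus $y_3$ is a $W^{1,2}_{loc}$ function of $(y_1,y_2)$. Since $\scal{dy,N}=0$, its weak gradient is the continuous map $-p_v(N)$.
\end{proof}

In this situation we say that the front is \emph{unbranched} at $P$. The remaining points of a non-constant front are its \emph{branch points}, and they are isolated.

\section{Complete solutions omitting four directions}
\label{sec:four}

In this section we construct the comparison surfaces. We fix a uniformly elliptic equation of minimal type and a set $A=\{a_1,a_2,a_3,a_4\}$ of four points of $\sph$. By Lemma~\ref{lem:sets} (i), the sets $\E^*_\nu$ are $K_1$-elliptic with $K_1:=K_0^3$. We write them as
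\[
\E_\nu^*=\{B\,;\,h(B)=\gamma(\nu,B^\circ)\},
\]
where $\gamma(\nu,0)=0$ and $\gamma(\nu,\cdot)$ has Lipschitz constant $k_1:=(K_1-1)/(K_1+1)$. The function $\gamma$ is continuous, since it is locally bounded and has closed graph.

Let $K:=2K_1$, and fix $q\in I_K$ with $1<q<2$ and $K\,(2/q-1)<1$. A field $B$ of symmetric endomorphisms of $T\sph$ can be viewed as a $1$-form with values in $\rr^3$. We denote by $\X$ the Banach space of such fields which belong to $L^q(\sph)$ and are closed on $\sph-A$ in the sense of distributions. Any $B\in\X$ has a primitive $X$ on the universal cover of $\sph-A$, unique up to a constant. The periods $\Pi_j(B)\in\rr^3$ around the points $a_j$ are continuous linear functions of $B$. Integrating over the circle $C_r$ of radius $r$ about $a_j$, we get $|\scal{\Pi_j(B),a_j}|\leq r\int_{C_r}|B|$ for a.e.\ small $r$. As $B\in L^1$, this forces
\[
\Pi_j(B)\in a_j^\perp.
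\]

Let $\V\subset\X$ be the cone of those fields which are $K_1$-saddles a.e. By (Q4), the primitive of any $B\in\V$ is locally a $K_1$-front whose normal is the identity of $\sph$.

\subsection{Poles and branch points}

We put $p_j:=p_{a_j}$. We fix $r_0>0$ such that the caps $\{|p_j|\leq 4r_0\}$ are disjoint and have radius less than $\pi/8$.

\begin{lemma}
\label{lem:poles}
Let $X$ be a primitive of $B\in\V$, and let $v$ be at distance less than $\pi/8$ from $a_j$. Then, on $\{0<|p_j|<2r_0\}$ we have
\begin{equation}
\label{eq:pole}
\pi_vX=\frac{\pi_v\Pi_j(B)}{2\pi i}\,\log\chi+F\circ\chi,
\end{equation}
where $\chi$ is a quasiconformal map of $\{|p_j|<2r_0\}$ onto $\dd$ with $\chi(0)=0$, and $F$ is holomorphic on $\dd$. Moreover, as functions of $W:=\log(p_j/r_0)$, the maps $X$ with $\|B\|_q\leq 1$ have a common modulus of continuity on $\{\re W\leq 0\}$.
\end{lemma}

\begin{proof}
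We may assume $\|B\|_q\leq 1$. In the variable $p=p_j$, the branches of $\pi_vX$ are $K$-quasiregular and share the same coefficient $\mu$. Thus (Q1) gives \eqref{eq:pole} with $F$ holomorphic on $\dd-\{0\}$. By quasisymmetry there is $\delta>0$ such that $|\chi(p')-\chi(p)|\leq|\chi(p)|/2$ whenever $|p'-p|\leq\delta\,|p|$. So $\log\chi$ has uniformly bounded oscillation on discs of a fixed radius in the variable $W$. Together with (Q4), this shows that the oscillation of $F\circ\chi$ on $\{r/2\leq|p|\leq r\}$ is at most $C\,r^{1-2/q}$, for $r\leq 3r_0/2$. Summing over dyadic annuli and using (Q1), we obtain
\[
|F\circ\chi|=O\big(|p|^{1-2/q}\big)=O\big(|\chi|^{-K(2/q-1)}\big)\quad\text{as } p\to 0.
\]
By the choice of $q$, the singularity of $F$ is removable. The maximum principle now bounds the oscillation of $F\circ\chi$ on $\{|p|\leq 3r_0/2\}$. Hence $\pi_vX$ has uniformly bounded oscillation on the discs of radius $1/3$ centered in $\{\re W\leq 0\}$. The last assertion follows from (Q2), applied with two different vectors $v$.
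\end{proof}

The number four enters through the following count.

\begin{lemma}
\label{lem:count}
If $B\in\V$ and $B\neq 0$, then $\Pi_j(B)\neq 0$ for all $j$, and the primitive $X$ has no branch points.
\end{lemma}

\begin{proof}
By \eqref{eq:pole} the branch points do not accumulate at $A$. Let $\nu_1,\dots,\nu_n$ be the points of $A$ together with the branch points. Near $\nu_l$, in the variable $p=p_{\nu_l}$, we have $\pi_{\nu_l}X=G\circ\chi$, where $\chi$ is quasiconformal, $\chi(0)=0$, and $G'$ is meromorphic of some order $o_l\geq-1$ at $0$. Here $o_l\geq 1$ at a branch point, and $o_l=-1$ only if $\nu_l=a_j$ with $\Pi_j(B)\neq 0$. It is therefore enough to prove that $\sum_lo_l=-4$.

Remove from $\sph$ small disjoint open discs $D_l$ centered at the points $\nu_l$, and call $\mathcal{U}$ the remaining set. For any continuous nowhere zero tangent field on $\mathcal{U}$, the indices along the circles $\partial D_l$ add up to $2$. Choose a unit field $e$ on $\mathcal{U}$, with indices $i_l$, and put $\nu':=\exp_\nu(\eps\,e(\nu))$. By Lemma~\ref{lem:front} and compactness, if $\eps$ is small then the chord $X(\nu')-X(\nu)$ is non-zero and almost parallel to $\nu^\perp$, for every $\nu\in\mathcal{U}$. Its tangent part is a second nowhere zero field $\tilde e$ on $\mathcal{U}$. Because $\pi_{\nu_l}$ involves a conjugation, the index of $\tilde e$ along $\partial D_l$ is minus the winding number of
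\[
\pi_{\nu_l}\big(X(\nu')-X(\nu)\big)=\frac{G(\chi(p'))-G(\chi(p))}{\chi(p')-\chi(p)}\cdot\frac{\chi(p')-\chi(p)}{p'-p}\cdot(p'-p),
\]
where $p$ and $p'$ are the coordinates of $\nu$ and $\nu'$.

For small $\eps$ the first factor is close to $G'(\chi(p))$, so it winds $o_l$ times. The third factor winds $i_l$ times. The second one is a nowhere zero function on the space of pairs of distinct points of a disc. The fundamental group of this space is generated by one turn of $p'$ around $p$, along which the factor does not wind, since $\chi$ is an orientation-preserving homeomorphism. So it winds along no loop. We conclude that $2=-\sum_l(o_l+i_l)=-\sum_lo_l-2$.
\end{proof}

\subsection{The comparison family}

We now turn Lemma~\ref{lem:count} into an a priori estimate.

\begin{lemma}
\label{lem:apriori}
\begin{itemize}
\item[(i)] Let $B_n\in\X$ satisfy $\|B_n\|_q=1$ and $|h(B_n)|\leq k_1|B_n^\circ|+g_n$, where $g_n\geq 0$ and $\|g_n\|_q\to 0$. Then a subsequence converges weakly to a non-zero element of $\V$.
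\item[(ii)] There is $C>0$ such that $\|B\|_q\leq C\,(\|g\|_q+|\Pi_1(B)|)$ whenever $B\in\X$, $g\geq 0$ and $|h(B)|\leq k_1|B^\circ|+g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B\in\X$ be the weak limit of a subsequence, and let $X_n$, $X$ be primitives. Fix $v\in\sph$ and $\tau\in(1/2,1)$. Take a small disc $D\subset\{\scal{\nu,v}>\tau\}$ with conformal coordinate $z$. Each $B_n$ is the sum of a $K_1$-saddle and a term of norm at most $g_n$. Hence, on $D$,
\[
(\pi_vX_n)_{\bar z}-\mu_n\,(\pi_vX_n)_z=e_n,\qquad \|e_n\|_q\to 0,
\]
with $\mu_n$ as in \eqref{eq:beltrami} for the constant $K_1/\tau$. We extend $\mu_n$ and $e_n$ by zero.

Suppose that $D$ misses $A$. The functions $\mathcal{C}(I-\mu_n\mathcal{B})^{-1}e_n$ solve the same equations and tend to $0$ in $W^{1,q}(D)$. Subtracting them from $\pi_vX_n$, we obtain by (Q4) a sequence of $(K_1/\tau)$-quasiregular maps which is locally bounded up to constants. By (Q2), $\pi_vX$ is $(K_1/\tau)$-quasiregular on $D$. As $v$, $\tau$ and $D$ are arbitrary, $B\in\V$.

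Assume that $B=0$, so that $\Pi_j(B_n)\to 0$ for all $j$. Let $D$ be centered at $v$, with $z(v)=0$ and $D\cap A\subset\{v\}$. Put $w_n:=\pi_vX_n$ if $v\notin A$, and
\[
w_n:=\pi_vX_n-\frac{\pi_v\Pi_j(B_n)}{2\pi i}\,\log z\quad\text{if } v=a_j.
\]
Then $w_n\in W^{1,q}(D)$ and $Dw_n\to 0$ weakly. After subtracting constants, $w_n\to 0$ in $L^q(D)$ by Rellich's theorem. Since $1/z\in L^q(D)$, we also have $(w_n)_{\bar z}-\mu_n(w_n)_z\to 0$ in $L^q(D)$. Using (Q4) with a cut-off function, we infer that $B_n\to 0$ in $L^q$ near $v$. As $v$ is arbitrary, this contradicts $\|B_n\|_q=1$ and proves (i).

If (ii) failed, then (i) would provide a non-zero $B\in\V$ with $\Pi_1(B)=0$. This is excluded by Lemma~\ref{lem:count}.
\end{proof}

From now on we identify $a_1^\perp$ with $\cc$.

\begin{theorem}
\label{th:voss}
For any $c\in\cc$ there is a unique $B_c\in\X$ such that $\Pi_1(B_c)=c$ and $B_c(\nu)\in\E_\nu^*$ a.e. These fields and their primitives $X_c$ have the following properties:
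\begin{itemize}
\item[(i)] $B_0=0$, $B_c-B_{c'}\in\V$, and $C^{-1}|c-c'|\leq\|B_c-B_{c'}\|_q\leq C\,|c-c'|$.
\item[(ii)] If $c\neq 0$, then $X_c$ parameterizes a complete solution of \eqref{eq:main} whose Gauss map is the universal covering of $\sph-A$.
\end{itemize}
\end{theorem}

\begin{proof}
For $t\in[0,1]$ we define $T_t:\X\to L^q(\sph)\times\cc$ by
\[
T_t(B):=\big(h(B)-t\,\gamma(\cdot,B^\circ),\,\Pi_1(B)\big).
\]
Lemma~\ref{lem:apriori} (ii), applied to $B-B'$, gives
\begin{equation}
\label{eq:bilip}
\|B-B'\|_q\leq C\,\|T_t(B)-T_t(B')\|,
\end{equation}
with $C$ independent of $t$. In particular, each $T_t$ is injective.

Let us check that the linear map $T_0$ is onto. Let $\X_0\subset\X$ be the subspace where all the periods vanish. If $B\in\X_0$ has primitive $X\in W^{1,q}(\sph)$, then $s:=\scal{X,\nu}$ satisfies $X=\nabla s+s\,\nu$. Thus
\[
\X_0=\{\nabla^2s+sI\,;\,s\in W^{2,q}(\sph)\}.
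\]
The range of $\Delta+2$ has codimension $3$ in $L^q(\sph)$, so that $T_0(\X_0)$ has codimension $5$. As $T_0$ is injective, it suffices to see that $\dim(\X/\X_0)\geq 5$.

The quadruples $(\Pi_j)$ with $\Pi_j\in a_j^\perp$ and $\sum_j\Pi_j=0$ form a space of dimension at least $5$. Given one of them, take a positively oriented stereographic coordinate $z$ which is finite on $A$, and set
\[
s(\nu):=\frac{1}{2\pi}\sum_{j=1}^4\scal{\Pi_j,\nu}\,\arg\big(z(\nu)-z(a_j)\big).
\]
The branches of $s$ are smooth on $\sph-A$, including the point $z=\infty$ because $\sum_j\Pi_j=0$. They differ by linear functions, so $\nabla^2s+sI$ is single-valued. This field is $O(1/|p_j|)$ near $a_j$, because $\scal{\Pi_j,a_j}=0$. Hence it belongs to $\X$, and its periods are the vectors $\Pi_j$. This shows that $T_0$ is onto.

If $T_t$ is onto, then the equation $T_{t'}(B)=w$ can be written as
\[
B=T_t^{-1}\big(w+T_t(B)-T_{t'}(B)\big).
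\]
By \eqref{eq:bilip} the right-hand side is a contraction when $|t-t'|<1/C$. After finitely many steps we find that $T_1$ is onto. We put $B_c:=T_1^{-1}(0,c)$. Statement (i) follows from \eqref{eq:bilip}, the continuity of $\Pi_1$ and the ellipticity of $\E^*_\nu$.

Let $c\neq 0$. By Lemmas~\ref{lem:count} and \ref{lem:front}, $X_c$ is locally a homeomorphism onto the graph of a $C^1$ function $u$ over a tangent plane $v^\perp$, and the normal at $X_c(\nu)$ is $\nu$. Up to a reflection, $Du$ is the inverse of the quasiconformal map $p_v\mapsto\pi_vX_c$. By (Q4), $u\in W^{2,q'}_{loc}$ for some $q'>2$. The shape operator is $B_c^{-1}\in\E_\nu$ a.e., and so $u$ is a $C^2$ solution by Lemma~\ref{lem:regularity}. Finally, all the periods are non-zero. By \eqref{eq:pole}, a suitable linear function of $X_c$ equals $\log|\chi|+O(1)$ near $a_j$. Thus every curve tending to $a_j$ has infinite length. The induced metric is then complete on $\sph-A$, and also on its universal cover.
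\end{proof}

\section{Solutions with bounded curvature omitting five directions}
\label{sec:five}

The goal of this section is the following result.

\begin{theorem}
\label{th:bounded}
Let $\Sg$ be a complete solution of a uniformly elliptic equation of minimal type. If $|S|$ is bounded and the Gauss map omits five points, then $\Sg$ is a plane.
\end{theorem}

We argue by contradiction. After a dilation and a passage to the universal cover, we assume throughout the section that $\Sg$ is complete and simply connected, that $|S|\leq 1$, and that $N$ is non-constant and omits $a_1,\dots,a_5$. We use the notation of Section~\ref{sec:four} for $A=\{a_1,\dots,a_4\}$. From now on $K$ stands for a sufficiently large constant depending only on $k$.

We give $\Sg$ the orientation opposite to the one induced by $N$. Then $x$ is a $1$-front and $N$ is $K_0$-quasiregular. In particular $S$ is invertible a.e. As $N$ lifts to the universal cover of $\sph-A$, we can define
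\[
y_c:=x-X_c\circ N:\Sg\to\rr^3,\qquad c\in\cc.
\]
Almost everywhere $dy_c=(S^{-1}-B_c(N))\,S\,dx$, and both $S^{-1}$ and $B_c(N)$ belong to $\E_N^*$. Hence $y_c$ is a $K$-front with normal $N$. We may take $y_0=x$.

\subsection{Limits along sequences of points}
\label{subsec:limits}

For $j=1,\dots,4$, a loop in $N^{-1}(\{|p_j|<r_0\})$ is mapped by $N$ to a loop which is contractible in $\sph-A$. So we can fix a continuous branch $W_j$ of $\log(p_j(N)/r_0)$ on this open set. It is $K$-quasiregular. We define
\[
\Om_j:=\{\re W_j\leq-2\},\qquad \Ga_j:=\{-3\leq\re W_j\leq-2\}.
\]

Since $|S|\leq 1$, for small $\rho>0$ every $P\in\Sg$ has a neighbourhood which is a graph of slope at most $1$ over the disc of radius $\rho$ in its tangent plane. Identifying this disc with $\dd$ by a similarity, we get a positive parameterization $\iota_P:\dd\to\Sg$ with $\iota_P(0)=P$. We fix $\rho$ so small that the oscillation of $p_j(N)$ on $\iota_P(\dd)$ is less than $e^{-4}r_0$ whenever $\iota_P(\dd)$ meets $\Om_j$. Then $W_j$ is defined on $\iota_P(\dd)$ for all $P\in\Om_j$, and
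\begin{equation}
\label{eq:charts}
|W_j\circ\iota_P-W_j(P)|<1\ \text{ if } P\in\Ga_j,\qquad \iota_P(\dd)\subset\Om_j\ \text{ if } P\in\Om_j-\Ga_j.
\end{equation}
If $P$ lies in none of the sets $\Om_j-\Ga_j$, then $N(\iota_P(\dd))$ stays in a fixed compact subset of $\sph-A$.

Let $\Om\subset\Sg$, and let $g$ be a $K$-quasiregular map, or a $K$-front with normal $N$, defined on the sets $\iota_P(\dd)$ with $P\in\Om$. We write $g^P:=g\circ\iota_P-g(P)$. A \emph{limit of $g$ along} a sequence $(P_n)$ is the limit of a subsequence of $g^{P_n}$. We tacitly choose it so that $x^{P_n}$ and $N\circ\iota_{P_n}$ also converge. We say that
\begin{itemize}
\item $g$ is \emph{tame} on $\Om$ if the maps $g^P$, $P\in\Om$, are uniformly bounded;
\item $g$ is \emph{regular} on $\Om$ if it is tame and all its limits along sequences in $\Om$ are unbranched at $0$;
\item $g$ \emph{collapses} along $(P_n)$ if $g^{P_n}\to 0$.
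\end{itemize}
By (Q2), the limits of a tame map form a compact set. Constant sequences are allowed, so a regular map is unbranched at every point of $\Om$. The immersion $x$ is regular on $\Sg$.

We will often \emph{recenter} a limit $G$ along $(P_n)$ at a point $\xi\in\dd$, by passing to $P_n':=\iota_{P_n}(\xi)$. The maps $\iota_{P_n}^{-1}\circ\iota_{P_n'}$ are uniformly bi-Lipschitz near $0$. Hence, if $g$ is tame on a set containing the points $P_n'$, it has a limit along $(P_n')$ whose germ at $0$ is the germ of $G$ at $\xi$, up to a constant and a homeomorphism. If $G$ is constant, so is this new limit.

The next lemma produces branch points. It does not refer to $\Sg$.

\begin{lemma}
\label{lem:winding}
Let $g_n$ and $w_n$ be $K$-quasiregular maps on $\dd$ such that $w_n(0)=0$, $g_n\to 0$ and $w_n\to w$, with $w$ non-constant. For each $n$, let $Y_{n,\la}$ be $K$-quasiregular maps on $\dd$ which vanish at $0$ and depend continuously on $\la\in\overline{\dd}$. Assume that
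\begin{itemize}
\item[(a)] $Y_{n,0}=0$, and $Y_{n,\la}-Y_{n,\la'}$ is injective for $\la\neq\la'$;
\item[(b)] the family $\{Y_{n,\la}\,;\,n\in\mathbb{N},\,|\la|=1\}$ is locally bounded and has no constant limit.
\end{itemize}
Then there is no neighbourhood of $0$ on which the maps $G_{n,\la}:=g_n-Y_{n,\la}\circ w_n$ are $K$-quasiregular and unbranched for all large $n$ and all $\la\in\overline{\dd}$.
\end{lemma}

\begin{proof}
Suppose that there is such a neighbourhood. Choose in it a closed disc $D$, near which $w$ is injective and $|w|<1/2$, and two distinct points $\xi,\xi'\in D$. By (a), (b) and (Q3), all limits of the family in (b) are injective. So every limit of maps $G_{n,\la_n}$, with $n\to\infty$ and $|\la_n|=1$, is injective near $D$. By (Q3), for large $n$ the maps $w_n$ and $G_{n,\la}$, $|\la|=1$, are injective on $D$. For the same reason, the functions
\[
\beta_n(\la):=Y_{n,\la}(w_n(\xi'))-Y_{n,\la}(w_n(\xi))
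\]
are bounded away from $0$ on $\partial\dd$, uniformly for large $n$.

By (a), $\beta_n$ is a continuous injection of $\overline{\dd}$ with $\beta_n(0)=0$. Thus its winding number along $\partial\dd$ is $\pm 1$. Since $g_n\to 0$, for a fixed large $n$ the loop
\[
\la\in\partial\dd\longmapsto G_{n,\la}(\xi')-G_{n,\la}(\xi)
\]
also has winding number $\pm1$. By injectivity, this number does not change as $\xi'$ approaches $\xi$. However, (Q3) and the compactness of $\overline{\dd}$ give a neighbourhood of $\xi$ on which all the maps $G_{n,\la}$, $\la\in\overline{\dd}$, are injective. For $\xi'$ in that neighbourhood the loop is contractible in $\cc-\{0\}$, a contradiction.
\end{proof}

\subsection{Barriers near an omitted direction}
\label{subsec:barriers}

In this subsection we fix $j$ and write $p$, $W$, $\Om$, $\Ga$ for $p_j$, $W_j$, $\Om_j$, $\Ga_j$. We also put $a:=a_j$.

Let $Q:a^\perp\to\nu^\perp$ be the orthogonal projection and $\sigma:=\scal{\nu,a}$. Then $d\nu=\sigma\,Q\,dp$. If $dX=B\,d\nu$, the projection of $X$ onto $a^\perp$ has differential $M:=\sigma\,Q^tBQ$ with respect to $p$. For $z:=\pi_aX$ we have $z_{\bar p}=h(M)$, while $z_p=\frac12(M_{11}-M_{22})-iM_{12}$ represents $M^\circ$ isometrically. By Lemma~\ref{lem:sets} (ii), the condition $B\in\E^*_\nu$ becomes a nonlinear Beltrami equation
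\begin{equation}
\label{eq:nonlinear}
z_{\bar p}=\HH(p,z_p),\qquad |p|<r_0.
\end{equation}
Here $\HH$ is continuous, and $\HH(p,\cdot)$ is defined on $\cc$ with Lipschitz constant at most $(2K_1-1)/(2K_1+1)$. Both $\pi_aX_c$ and, near the points where $S$ is invertible, $\pi_ax$ solve \eqref{eq:nonlinear}.

Our barriers solve \eqref{eq:nonlinear} in the variable $w=\log(p/r_0)$. They are obtained as the principal solutions of Bojarski and Iwaniec, see \cite[Ch.~8]{aim}. The essential point is (iii).

\begin{lemma}
\label{lem:barriers}
Given $c\in\cc$ and an integer $m\geq 6$, there are $K$-quasiregular maps $Y_\la=Y_\la^{c,m}:\cc\to\cc$, for $\la\in\cc$, with these properties:
\begin{itemize}
\item[(i)] $Y_\la(w)=Z_\la(e^{w/m})$, where $Z_\la(\zeta)$ is continuous in $(\la,\zeta)\in\cc^2$, $Z_0=0$, and $Z_\la-Z_{\la'}$ is injective for $\la\neq\la'$.
\item[(ii)] On $\{\re w<0\}$, the map $\pi_aX_c+Y_\la$ solves \eqref{eq:nonlinear} as a local function of $p=r_0e^w$.
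\item[(iii)] There is $C_0$, depending only on $k$, such that for $-m/2\leq\re w\leq 0$
\begin{align*}
|Y_\la(w')-Y_\la(w)|&\leq C_0\,|\la|&&\text{if } |w'-w|\leq 1,
\\
|Y_\la(w')-Y_\la(w)|&\geq C_0^{-1}\,|\la|&&\text{if } |w'-w|=1/2.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
The function $\phi:=(\pi_aX_c)_p$ is single-valued. Put $p(\zeta):=r_0\zeta^m$ and
\[
\HH_m(\zeta,\theta):=\overline{p'(\zeta)}\,\Big\{\HH\Big(p,\phi(p)+\frac{\theta}{p'(\zeta)}\Big)-\HH\big(p,\phi(p)\big)\Big\},\qquad p=p(\zeta),
\]
for $0<|\zeta|<1$. Let $\HH_m:=0$ for the other values of $\zeta$. Then $\HH_m(\zeta,0)=0$, and $\HH_m(\zeta,\cdot)$ has the same Lipschitz bound as $\HH(p,\cdot)$. We look for $Z\in W^{1,2}_{loc}(\cc)$ with
\begin{equation}
\label{eq:cover}
Z_{\bar\zeta}=\HH_m(\zeta,Z_\zeta),\qquad Z=m\la\,\zeta+O(1/\zeta)\ \text{ at infinity}.
\end{equation}
This is equivalent to $Z=m\la\,\zeta+\mathcal{C}\psi$, with $\psi\in L^2(\dd)$ and $\psi=\HH_m(\cdot,m\la+\mathcal{B}\psi)$. By the contraction principle there is exactly one solution $Z_\la$, and $Z_0=0$. The difference of two solutions satisfies \eqref{eq:beltrami}. Hence
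\begin{equation}
\label{eq:principal}
Z_\la-Z_{\la'}=m\,(\la-\la')\,\chi_{\la,\la'},
\end{equation}
where $\chi_{\la,\la'}$ is a principal $K$-quasiregular map. Now (Q5) gives (i), and (ii) holds by the definition of $\HH_m$.

To prove (iii), let $\la\neq 0$ and $\omega:=e^{2\pi i/m}$. The differential equation in \eqref{eq:cover} is lifted from the variable $p$, so it is invariant under $\zeta\mapsto\omega\zeta$. By uniqueness, $Z_\la(\omega\zeta)=Z_{\omega\la}(\zeta)$. From \eqref{eq:principal} we get
\[
Z_\la(\omega\zeta)-Z_\la(\zeta)=m\,(\omega-1)\,\la\,\chi(\zeta),
\]
with $\chi$ principal. Evaluating at $\zeta=0$ we see that $\chi(0)=0$. By (Q5), $|\chi|$ lies between two positive constants on $\{e^{-1/2}\leq|\zeta|\leq 1\}$. Also $4\leq m\,|\omega-1|\leq 2\pi$. Therefore, for $\zeta=e^{w/m}$ with $w$ as in (iii), the number $|Z_\la(\omega\zeta)-Z_\la(\zeta)|$ is comparable to $|\la|$, with constants depending only on $k$. Finally, for $\zeta'=e^{w'/m}$ the ratio
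\[
\frac{|\zeta'-\zeta|}{|\omega\zeta-\zeta|}=\frac{|e^{(w'-w)/m}-1|}{|\omega-1|}
\]
has an absolute upper bound if $|w'-w|\leq 1$, and an absolute positive lower bound if $|w'-w|=1/2$. The quasisymmetry of $Z_\la$ yields both inequalities.
\end{proof}

On $N^{-1}(\{|p|<r_0\})$ we consider the maps
\begin{equation}
\label{eq:gla}
g_\la=g_\la^{c,m}:=\pi_ay_c-Y_\la^{c,m}\circ W=\pi_ax-(\pi_aX_c+Y^{c,m}_\la)\circ W.
\end{equation}
Near almost every point, $g_\la$ is the composition of $p(N)$ with a difference of two solutions of \eqref{eq:nonlinear}. So $g_\la$ is $K$-quasiregular.

The next result transfers information from the collar $\Ga$ to the whole of $\Om$. Note that, by Theorem~\ref{th:voss} (i) and (Q4), each $y_c$ is tame on $\Ga$, and $|y_c^P-y_{c'}^P|\leq C\,|c-c'|$ for $P\in\Ga$.

\begin{proposition}
\label{prop:cusp}
Let $\Lambda\subset\cc$ be a compact set such that $y_c$ is regular on $\Ga$ for all $c\in\Lambda$. Then there is $\la_0>0$ with the following property. If $c\in\Lambda$ and $y_c$ is regular on $\Om$, then $g_\la^{c,m}$ is unbranched at every point of $\Om$, for all $m\geq 6$ and $|\la|\leq\la_0$.
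\end{proposition}

\begin{proof}
The limits of the maps $\pi_ay_c$, $c\in\Lambda$, along sequences in $\Ga$ form a compact set of maps unbranched at $0$. By (Q3) there is $\delta>0$ such that any $K$-quasiregular map at uniform distance at most $\delta$ from one of them is unbranched at $0$. Put $\la_0:=\delta/C_0$. From \eqref{eq:charts} and Lemma~\ref{lem:barriers} (iii) we obtain that
\begin{equation}
\label{eq:collar}
g_\la^{c,m}\text{ is regular on }\Ga,\quad\text{for } c\in\Lambda,\ m\geq 6,\ |\la|\leq\la_0.
\end{equation}

Now fix $m$ and $c\in\Lambda$ with $y_c$ regular on $\Om$. The map $\zeta:=e^{W/m}$ is $K$-quasiregular, and $0<|\zeta|<1$. So any sequence in $\Om$ has a subsequence $(P_n)$ for which $y_c^{P_n}$ and $\zeta\circ\iota_{P_n}$ converge. By Lemma~\ref{lem:barriers} (i), the maps $g_\la$ are tame on $\Om$, and $g_\la^{P_n}$ converges to some $G_\la$, uniformly for $|\la|\leq\la_0$. By (Q3), the limit of $\zeta\circ\iota_{P_n}$ is either identically zero or nowhere zero.

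\emph{Step 1. If $|\la|\leq\la_0$, then $g_\la$ collapses along no sequence in $\Om$.} Otherwise, consider the limits in $[-\infty,-2]$ of $\re W(P_n)$, over all sequences in $\Om$ along which $g_\la$ collapses. By a diagonal argument they form a closed set. Let $t$ be its maximum, attained for a sequence $(P_n)$. By \eqref{eq:collar} we may assume that $P_n\in\Om-\Ga$.

If $t=-\infty$, then $\zeta\circ\iota_{P_n}\to 0$. Hence $Y_\la\circ W$ collapses along $(P_n)$, and so does $\pi_ay_c$. This contradicts the regularity of $y_c$.

If $t$ is finite, then $W$ has a limit $W_\infty$ along $(P_n)$. By Lemmas~\ref{lem:poles} and \ref{lem:barriers} (i), the map $\pi_aX_c+Y_\la$ is uniformly continuous on $\{\re w\leq 0\}$. Since $\pi_ax$ does not collapse, \eqref{eq:gla} shows that $W_\infty$ is non-constant. So there is $\xi\in\dd$ with $\re W_\infty(\xi)>0$. The points $\iota_{P_n}(\xi)$ lie in $\Om$ by \eqref{eq:charts}, and recentering at $\xi$ contradicts the maximality of $t$.

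\emph{Step 2.} Let $E$ be the set of $\la$ in the disc $\{|\la|\leq\la_0\}$ for which $g_\la$ is not regular on $\Om$. It is closed, by compactness and (Q3). Take $\la\in E$. By Step 1 there is a sequence $(P_n)$ in $\Om$ for which $G_\la$ is non-constant and has a branch point at $0$. By \eqref{eq:collar} and \eqref{eq:charts} we may assume that $\iota_{P_n}(\dd)\subset\Om$. If $\la'$ is close to $\la$, then $G_{\la'}$ has a branch point by (Q3). Recentering at that point shows that $\la'\in E$. Thus $E$ is open and closed in the disc. As $0\notin E$, it is empty.
\end{proof}

A first consequence is that $N$ cannot approach $a$ faster than exponentially.

\begin{corollary}
\label{cor:tame}
The map $W$ is tame on $\Om$.
\end{corollary}

\begin{proof}
For $P\in\Om$, let $r(P)$ be the largest $r\leq\rho/4$ such that $|W-W(P)|\leq 1$ on the closed intrinsic ball $B(P,r)$. This function has a positive lower bound on compact sets, and it equals $\rho/4$ on $\Ga$. By \eqref{eq:charts} it suffices to prove that $\inf_\Om r>0$.

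Suppose not. Start from a point with $r(P)<\rho/16$. As long as there is $P'\in B(P,4r(P))$ with $r(P')<r(P)/2$, replace $P$ by $P'$. By \eqref{eq:charts} this process stays in a compact subset of $\Om$, and so it stops. We obtain points $P_n$ with $r_n:=r(P_n)\to 0$, such that $B(P_n,4r_n)\subset\Om$ and $r\geq r_n/2$ on this ball. Thus $|W-W(P_n)|\leq 8$ on $B(P_n,4r_n)$. For $\xi\in\dd$, put
\[
w_n(\xi):=W^{P_n}(2r_n\xi/\rho),\qquad g_n(\xi):=(\pi_ax)^{P_n}(2r_n\xi/\rho).
\]
Then $g_n\to 0$ and $|w_n|\leq 8$. Moreover, $|w_n|=1$ somewhere on $\{|\xi|\leq 1/2\}$. So a subsequence of $w_n$ has a non-constant limit.

Let $\la_0$ be given by Proposition~\ref{prop:cusp} for $\Lambda=\{0\}$. Choose integers $m_n\geq 6$ with $-m_n/2\leq\re W(P_n)$. With $c_n:=0$, we define for $w\in\dd$
\begin{equation}
\label{eq:pencil}
Y_{n,\la}(w):=Y^{c_n,m_n}_{\la_0\la}\big(W(P_n)+w\big)-Y^{c_n,m_n}_{\la_0\la}\big(W(P_n)\big).
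\end{equation}
By Lemma~\ref{lem:barriers} (i) and (iii), these maps satisfy the hypotheses of Lemma~\ref{lem:winding}. But Proposition~\ref{prop:cusp} says that all the maps $g_n-Y_{n,\la}\circ w_n$ are unbranched, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:bounded}}

Combining Corollary~\ref{cor:tame}, Lemma~\ref{lem:poles} and Theorem~\ref{th:voss} (i), we see that every $y_c$ is tame on $\Sg$, and that
\begin{equation}
\label{eq:lipc}
|y_c^P-y_{c'}^P|\leq C\,|c-c'|,\qquad P\in\Sg,\quad c,c'\in\cc.
\end{equation}
Let $\mathcal{R}$ be the set of parameters $c$ for which $y_c$ is regular on $\Sg$. It contains $0$. It is open, by compactness, \eqref{eq:lipc} and (Q3). The rest of the proof has three steps, and the fifth point is only used in the first one.

\emph{Step 1. If $y_c$ collapses along $(P_n)$, then all the accumulation points of $N(P_n)$ lie in $A$.} Let $E$ be the set of $\nu\in\sph-A$ which are limits of $N(P_n)$, for some sequence along which $y_c$ collapses. By a diagonal argument, $E$ is closed in $\sph-A$. Take $\nu\in E$ and a corresponding sequence. Let $x_\infty$ and $N_\infty$ be the limits of $x^{P_n}$ and $N\circ\iota_{P_n}$. Near $0$ we have $x_\infty=X_c\circ N_\infty$, up to a constant. As $x_\infty$ is injective, $N_\infty$ is non-constant, and hence open. By recentering, $E$ contains a neighbourhood of $\nu$. Moreover $\nu\in N(\Sg)$, by (Q3). So $E$ is open and closed in $\sph-A$, and $a_5\notin E$. It follows that $E$ is empty.

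\emph{Step 2. The set $\mathcal{R}$ is closed.} Let $c_n\in\mathcal{R}$ tend to $c$. By recentering, the limits of $y_{c_n}$ are unbranched at every point of $\dd$. By \eqref{eq:lipc} and (Q3), each limit of $y_c$ is either unbranched or constant. Step 1 then shows that $y_c$ is regular on all the collars $\Ga_j$.

Suppose that $c\notin\mathcal{R}$. Then $y_c$ collapses along a sequence $(P_n)$. By Step 1 we may assume that $N(P_n)\to a_j$ and $P_n\in\Om_j-\Ga_j$, for some $j\leq 4$. By Corollary~\ref{cor:tame} we may also assume that $w_n:=W_j^{P_n}$ converges. Its limit is non-constant, for otherwise $X_c\circ N$ would collapse by Lemma~\ref{lem:poles}, and so would $x$. From \eqref{eq:lipc} we get
\[
g_n:=(\pi_{a_j}y_{c_n})^{P_n}\longrightarrow 0.
\]
We apply Proposition~\ref{prop:cusp} to $\Lambda:=\{c_n\,;\,n\in\mathbb{N}\}\cup\{c\}$, and we define $m_n$ and $Y_{n,\la}$ as in \eqref{eq:pencil}. The numbers $\la_0$ and $C_0$ do not depend on $n$, so the hypotheses of Lemma~\ref{lem:winding} hold. Since $c_n\in\mathcal{R}$, the proposition shows that all the maps $g_n-Y_{n,\la}\circ w_n$ are unbranched. This contradiction proves that $c\in\mathcal{R}$.

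\emph{Step 3. Conclusion.} We now know that $\mathcal{R}=\cc$, so that every $y_c$ is unbranched on $\Sg$. Fix $P\in\Sg$ and put $v:=N(P)$. Take any sequence in $\V$ whose norms lie between two positive constants. By Lemma~\ref{lem:apriori} (i), (Q4) and (Q2), a subsequence of the normalized primitives converges to a primitive of a non-zero element of $\V$. This limit is unbranched, by Lemma~\ref{lem:count}. By (Q3), there is therefore a disc $D\subset\sph-A$ centered at $v$ on which $\pi_vX$ is injective, for the primitive $X$ of any non-zero element of $\V$.

We identify $(D,v)$ conformally with $(\dd,0)$, and we set
\[
Y_{n,\la}:=\tfrac1n\,\pi_v\big(X_{n\la}-X_{n\la}(v)\big),\qquad g_n(\xi):=\tfrac1n\,(\pi_vx)^P(\eps\xi),\qquad w_n(\xi):=N(\iota_P(\eps\xi)),
\]
with a small fixed $\eps>0$. By Theorem~\ref{th:voss} (i) and the previous paragraph, the hypotheses of Lemma~\ref{lem:winding} are satisfied. But $g_n-Y_{n,\la}\circ w_n$ is the unbranched map $\xi\mapsto\frac1n(\pi_vy_{n\la})^P(\eps\xi)$. This last contradiction proves Theorem~\ref{th:bounded}. \qed

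\section{Curvature estimates and the four-point theorem}
\label{sec:main}

It remains to remove the curvature bound. We can do it because Theorem~\ref{th:bounded} asks for no differentiability of $f$, so that it also applies to the equations which arise as blow-up limits.

\begin{theorem}
\label{th:estimate}
Let $a_1,\dots,a_5$ be distinct points of $\sph$, and let $k\in[0,1)$ and $L\geq 0$. There is a constant $C$, depending only on these data, with the following property. Let $\Sg$ be a solution of a uniformly elliptic equation with constants $k$, $L$, $b$, whose Gauss map omits $a_1,\dots,a_5$. If the closed intrinsic ball $B(P,R)$ is compact, then
\[
|S|(P)\leq C\,\Big(b+\frac1R\Big).
\]
\end{theorem}

\begin{proof}
Otherwise there are solutions $\Sg_n$ with $|S_n|(P_n)>n\,(b_n+1/R_n)$. Let $P_n'$ maximize the function $|S_n|\,(R_n-d(P_n,\cdot))$ on $B(P_n,R_n)$, and put $\la_n:=|S_n|(P_n')\geq|S_n|(P_n)$. We translate $P_n'$ to the origin and dilate by $\la_n$. The new surfaces satisfy $|S|(P_n')=1$, and $|S|\leq 2$ on the compact ball $B(P_n',n/2)$. They solve equations $f_n$ with constants $k$, $L$ and $b_n/\la_n<1/n$.

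By \eqref{eq:e1}, \eqref{eq:e2} and the Arzel\`a-Ascoli theorem, a subsequence of $f_n$ converges locally uniformly to a function $f$, which defines a uniformly elliptic equation of minimal type. The surfaces are locally graphs over discs of a fixed radius, with uniform $C^{2,\alpha}$ bounds by Lemma~\ref{lem:regularity}. The usual diagonal argument for pointed immersions gives a complete surface $\Sg_\infty$, each point of which has a neighbourhood that is a $C^2$ limit of such graphs. This surface solves the equation $f$. It satisfies $|S|\leq 2$ everywhere and $|S|=1$ at its base point.

The Gauss map of $\Sg_\infty$ is thus non-constant and quasiregular, and so it has non-zero local degree at every point. If it took a value $a_j$, then the Gauss map of $\Sg_n$ would take it for large $n$. Hence it omits five points, which contradicts Theorem~\ref{th:bounded}.
\end{proof}

We can now state the main result of the paper.

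\begin{theorem}
\label{th:main}
For any uniformly elliptic equation \eqref{eq:main} of minimal type, we have:
\begin{itemize}
\item[(i)] The Gauss map of a complete solution which is not a plane omits at most four points of $\sph$.
\item[(ii)] Given four distinct points of $\sph$, there is a complete solution whose Gauss map omits these points and no others.
\end{itemize}
\end{theorem}

\begin{proof}
If five points are omitted, then Theorem~\ref{th:estimate} with $b=0$ and $R\to\infty$ gives $S=0$. This proves (i). Statement (ii) is contained in Theorem~\ref{th:voss}.
\end{proof}

We close with the two classes of surfaces mentioned in the title.

\begin{example}[Anisotropic minimal surfaces]
Let $\Phi$ be a positive, positively $1$-homogeneous $C^3$ function on $\rr^3-\{0\}$, not necessarily even. Suppose that the restriction $M(\nu)$ of $D^2\Phi(\nu)$ to $\nu^\perp$ is positive definite for every $\nu\in\sph$. The critical points of $\int_\Sg\Phi(N)\,da$ are the solutions of $\tr(M(N)\,S)=0$, see \cite{chodosh-li}. This is equation \eqref{eq:main} with
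\[
f(\nu,U)=-\frac{\tr(M(\nu)^\circ\,U)}{\tr M(\nu)}.
\]
If $m_1\geq m_2>0$ are the eigenvalues of $M$, then \eqref{eq:e1} holds with $k=\max\frac{m_1-m_2}{m_1+m_2}$ and $b=0$. Condition \eqref{eq:e2} holds because $M$ is Lipschitz. Hence, \emph{for every elliptic integrand, the Gauss map of a complete non-flat stationary surface omits at most four points, and four is attained}. The same is true for any Lipschitz field $M$ of positive definite endomorphisms, whether or not it comes from a functional.
\end{example}

\begin{example}[Weingarten surfaces]
Consider the relation $H=g(H^2-\det S)$, where $g$ is continuous on $[0,\infty)$, of class $C^1$ on $(0,\infty)$, and $g(0)=0$. Uniform ellipticity is the condition $4t\,g'(t)^2\leq k^2<1$. Then $f(\nu,U):=g(|U|^2)$ satisfies \eqref{eq:e1} and \eqref{eq:e2} with $L=b=0$. Hence \emph{the Gauss map of a complete, non-flat, uniformly elliptic Weingarten surface of minimal type omits at most four points}. This applies, for instance, to the surfaces whose principal curvatures have a constant negative ratio.

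Suppose instead that $g\in C^1([0,\infty))$, with $g(0)=0$, only satisfies $4t\,g'(t)^2<1$. The conclusion remains valid for the complete solutions with bounded curvature. Indeed, if $|S^\circ|\leq R$ we can replace $f$ by $g(\min\{|U|,R\}^2)$.
\end{example}

\begin{remarks}
1. For $f=0$, Theorem~\ref{th:main} reduces to the results of Fujimoto and Voss, which were not used in the proof.

2. Circular cylinders show that Theorem~\ref{th:main} (i) fails if $b>0$. What survives in that case, by Theorem~\ref{th:estimate}, is that a complete solution whose Gauss map omits five points satisfies $|S|\leq C\,b$.

3. We make no claim about non-uniformly elliptic equations when the curvature is unbounded, nor about the refinements of Fujimoto's theorem for values which are ramified or taken finitely often. The maps $y_c$ and the barriers of Section~\ref{subsec:barriers} are defined on $\Sg$ only because the points $a_j$ are omitted altogether.
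\end{remarks}

\end{document}
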